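\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=80pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{introthm}{Theorem}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
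\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mod}{\mathfrak{M}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\Ind}{\mathrm{Ind}}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\iHom}{\underline{\Hom}}
\newcommand{\iEnd}{\underline{\End}}

\begin{document}

\title{Simple $2$-representations form a projective variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in any characteristic, the indecomposable exact module categories over a finite tensor category form a projective variety, and so do the simple $2$-representations of a fiat monoidal category. We first prove that an algebra object is exact if and only if it is semistable in the sense of geometric invariant theory, with the Frobenius--Perron dimension as stability parameter. The semisimple module categories form an affine open subset of the variety, as does the Picard group in the braided case. The local dimension is bounded by the second cohomology of the dual category. Finally, we construct a complex fiat tensor category with finitely many simple $2$-representations and nonzero Davydov--Yetter cohomology. This answers a question of Paegelow in the negative.
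\end{abstract}

\maketitle

\section{Introduction}

This article gives a replacement for Ocneanu rigidity that holds without semisimplicity.

A fusion category in characteristic zero has finitely many indecomposable exact module categories \cite[Corollary 9.1.6]{EGNO}. This fails already for the category $\cT$ of modules over the Taft algebra of dimension $n^2$. For each divisor $d$ of $n$, Etingof and Ostrik \cite[Section 4.3]{EO04} found a one-parameter family $\cM_{d,\lambda}$ of semisimple $\cT$-module categories, and one non-semisimple module category. Paegelow \cite{Pae26} studied the $\cM_{d,\lambda}$ as simple $2$-representations, and asked what decides whether such families exist.

Some of the geometry of these families is known. Their infinitesimal theory, for a fixed action functor, is governed by Davydov--Yetter cohomology \cite{GHS23,FGSW26}. Meir \cite{Meir} showed that the cocycle deformations of a Hopf algebra in characteristic zero, which give the semisimple module categories of rank one, form an affine variety. For Sweedler's Hopf algebra, Gainutdinov and Laugwitz \cite{GL26} arranged all indecomposable exact module categories into two projective lines. Recently, Shimizu and Yadav \cite{SY26} identified the indecomposable exact module categories with the Lagrangian algebras in the Drinfeld center, as a set. We show that this set is always a projective variety. It is a categorical analogue of the variety of Lagrangian subalgebras studied by Evens and Lu \cite{EL01}.

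Let $\K$ be an algebraically closed field of arbitrary characteristic. Categories and functors are $\K$-linear, and $2$-representations are finitary. A variety is a reduced separated $\K$-scheme of finite type, possibly reducible. We fix a finite tensor category $\cC$.

Our first result translates exactness into geometric invariant theory.

\begin{introthm}[Theorems \ref{thm:numerical} and \ref{thm:git}]
An algebra $A$ in $\cC$ is exact if and only if
\[
\sum_{p\in\Z}p\,\FP(\gr^pA)\leq 0
\]
for every decreasing algebra filtration of $A$. Hence, in the variety of algebras with given composition factors, the exact algebras are precisely the semistable points for a suitable character.
\end{introthm}

The next theorem is the main result. We write $\cC^*_{\cM}$ for the dual of $\cC$ with respect to $\cM$.

\begin{introthm}[Theorems \ref{thm:moduli} and \ref{thm:affine}, Proposition \ref{prop:dim}]
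The equivalence classes of indecomposable exact $\cC$-module categories are the points of a projective variety $\Mod(\cC)$ with the following properties.
\begin{enumerate}
\item Every family of simple algebras in $\cC$ over a variety $S$ induces a morphism $S\to\Mod(\cC)$. These morphisms determine the topology of $\Mod(\cC)$.
\item The semisimple module categories form an affine open subset. If $\cC$ is braided, so do the invertible module categories.
\item The dimension of $\Mod(\cC)$ at $\cM$ is at most $\dim\Ext^2_{\cC^*_{\cM}}(\one,\one)$.
\end{enumerate}
\end{introthm}

Thus the indecomposable exact module categories fall into finitely many irreducible families, and every one-parameter family has a unique limit. Moreover, every component of positive dimension contains a non-semisimple module category. For the Taft category, the non-semisimple module categories turn out to be the limits of the $\cM_{d,\lambda}$ as $\lambda\to\infty$, see Example \ref{ex:taft}.

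Projectivity extends to fiat categories in the sense of \cite{MM11}, which need not be abelian.

\begin{introthm}[Theorem \ref{thm:fiat}]
The equivalence classes of simple $2$-representations of a fiat monoidal category are the points of a projective variety.
\end{introthm}

Following \cite{Pae26}, a \emph{fiat tensor category} is a pivotal finite tensor category of finite representation type. The Question in \cite[Section 1]{Pae26} concerns such a category in characteristic zero. It asks whether the number of its simple $2$-representations is finite exactly when the Davydov--Yetter groups $\mathrm{H}^i(F)$, $i>0$, vanish for all monoidal functors $F$ from it to fiat tensor categories. The answer is no.

\begin{introthm}[Theorem \ref{thm:counter}]
There is a non-semisimple fiat tensor category over $\mathbb{C}$ which has finitely many simple $2$-representations, and a tensor functor $F$ from it to a pivotal fusion category such that $\mathrm{H}^i(F)\neq 0$ for some $i>0$.
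\end{introthm}

By Theorem 2, the set $\Mod(\cC)$ is finite if $\Ext^2(\one,\one)$ vanishes in every tensor category Morita equivalent to $\cC$. We do not know the converse. In characteristic zero, it would follow from a positive answer to the next question.

\medskip
\textbf{Question:} In characteristic zero, is the bound in Theorem 2(iii) always an equality?
\medskip

In short, without semisimplicity the space of simple $2$-representations need not be finite, but it is always complete.

Section \ref{sec:algebras} introduces the varieties of algebra objects. Section \ref{sec:git} proves Theorem 1, by applying King's criterion \cite{King} and the description of exact algebras due to Coulembier, Stroi\'nski and Zorman \cite{CSZ}. Section \ref{sec:moduli} constructs and studies $\Mod(\cC)$. Section \ref{sec:fiat} treats fiat categories, and Section \ref{sec:counter} contains the counterexample.

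\section{Algebra objects and their varieties}\label{sec:algebras}

\subsection{Exact algebras}

Let $S_i$, $i\in I$, be the simple objects of $\cC$, let $P_i$ be their projective covers, and put $P:=\bigoplus_iP_i$. Recall that $\FP(\cC)=\sum_i\FP(S_i)\FP(P_i)$.

Algebras are associative, unital and nonzero, and their multiplication is denoted by $\mu$. For subobjects $X,Y$ of an algebra $A$, we write $X\cdot Y$ for the image of $X\otimes Y$ in $A$. Ideals are two-sided unless stated otherwise. The category of right $A$-modules is denoted by $\cC_A$.

\begin{definition}
An algebra $A$ in $\cC$ is called
\begin{itemize}
\item \emph{simple} if its only ideals are $0$ and $A$;
\item \emph{indecomposable} if it is not a product of two algebras;
\item \emph{exact} if $P\otimes m$ is projective for every $m\in\cC_A$.
\end{itemize}
\end{definition}

\begin{theorem}[{\cite[Theorem 7.1]{CSZ}}]\label{thm:csz}
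For an algebra $A$ in $\cC$, the following are equivalent: $A$ is exact; $A$ has no nonzero nilpotent ideal; $A$ is a finite product of simple algebras.
\end{theorem}

In particular, $A$ is simple if and only if $\cC_A$ is indecomposable and exact. Conversely, if $m$ is a nonzero object of an indecomposable exact module category $\cM$, then $\cM\simeq\cC_{\iEnd(m)}$, where $\iEnd(m)=\iHom(m,m)$ is the internal Hom \cite[Section 7.10]{EGNO}. So indecomposable exact module categories correspond to Morita classes of simple algebras.

\begin{lemma}\label{lem:form}
Let $\cM$ be an exact module category, and put $b(m,m'):=\FP\iHom(m,m')$.
\begin{enumerate}
\item The function $b$ is additive on short exact sequences in each variable, and symmetric.
\item If $\cM$ is indecomposable, then $b(m,m')=f(m)f(m')$ for an additive function $f$ which is positive on nonzero objects.
\item If $m$ is simple, then $b(m,m)\leq\FP(\cC)$.
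\end{enumerate}
\end{lemma}

\begin{proof}
The functor $\iHom$ is biexact, and $\iHom(X\otimes m,Y\otimes m')\cong Y\otimes\iHom(m,m')\otimes X^*$ \cite[Section 7.9]{EGNO}. Hence $b$ is biadditive, and
\[
b(X\otimes m,m')=\FP(X)\,b(m,m')=b(m,X\otimes m').
\]
Since $\iHom$ vanishes between different indecomposable summands of $\cM$, we may assume that $\cM$ is indecomposable. Then $b$ is positive on nonzero objects, and $\bigoplus_iS_i$ acts on the Grothendieck group of $\cM$ by a matrix with positive entries \cite[Sections 7.6 and 7.7]{EGNO}. By the Perron--Frobenius theorem, this matrix has a unique positive eigenfunctional up to scaling. All the $b(m,-)$ and $b(-,m')$ are multiples of it. This gives (i) and (ii), with $f(X\otimes m)=\FP(X)f(m)$.

Let $m$ be simple and put $a_i:=\dim\Hom(P_i\otimes m,m)=[\iEnd(m):S_i]$. Since $m^{\oplus a_i}$ is a quotient of $P_i\otimes m$, applying $f$ gives $a_i\leq\FP(P_i)$. This proves (iii).
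\end{proof}

\subsection{Families of algebras}

We identify $X\in\cC$ with the functor $Q\mapsto X(Q):=\Hom(Q,X)$ on projective objects. For a commutative Noetherian $\K$-algebra $R$, let $\cC[R]$ be the category of contravariant linear functors from the projective objects of $\cC$ to finitely generated $R$-modules. Day convolution extends the tensor product of $\cC=\cC[\K]$ to $\cC[R]$.

For projective $Q$, the functor $(X,Y)\mapsto\Hom(Q,X\otimes Y)$ is biexact. It is therefore represented by a projective object of $\cC\boxtimes\cC$, cf. \cite[Section 1.11]{EGNO}. So there are finite-dimensional vector spaces $T^Q_{ij}$ and natural isomorphisms
\begin{equation}\label{eq:day}
(X\otimes Y)(Q)\cong\bigoplus_{i,j\in I}T^Q_{ij}\otimes_{\K}X(P_i)\otimes_RY(P_j),\qquad X,Y\in\cC[R].
\end{equation}
Call $X\in\cC[R]$ \emph{flat} if all $X(P_i)$ are projective $R$-modules. By \eqref{eq:day}, the tensor product preserves flatness and commutes with base change.

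\begin{definition}
A \emph{family of algebras} over $\operatorname{Spec}R$ is a flat algebra in $\cC[R]$. Families over an arbitrary variety are defined by gluing.
\end{definition}

Fix a nonzero $\alpha\in\Z_{\geq0}^I$, and put $\FP(\alpha):=\sum_i\alpha_i\FP(S_i)$. Consider algebras $A$ with $A(P_i)=\K^{\alpha_i}$. Such an algebra is given by the matrices of the action of $\End(P)$, a vector describing the unit, and linear maps
\[
\bigoplus_{i,j}T^{P_l}_{ij}\otimes\K^{\alpha_i}\otimes\K^{\alpha_j}\to\K^{\alpha_l},\qquad l\in I,
\]
subject to polynomial equations. We obtain a closed subscheme $\Alg_\alpha$ of a faithful linear representation of the reductive group $G_\alpha:=\prod_i\mathrm{GL}_{\alpha_i}$. The $G_\alpha$-orbits in $\Alg_\alpha$ are the isomorphism classes, and every family is locally given by a morphism to some $\Alg_\alpha$. Except when computing tangent spaces, we give $\Alg_\alpha$ and its subsets their reduced structure.

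\begin{lemma}\label{lem:closed}
The indecomposable algebras form a closed subset $\Ind_\alpha$ of $\Alg_\alpha$.
\end{lemma}

\begin{proof}
The complement is the union of the images of the morphisms $G_\alpha\times\Alg_\beta\times\Alg_\gamma\to\Alg_\alpha$ with $\beta+\gamma=\alpha$, so it is constructible. Let $R=\K[[t]]$. To see that the complement is open, it suffices to show that a flat algebra $A$ in $\cC[R]$ with $A/tA=B'\times B''$ is itself a product.

The category of right $A$-modules has the projective generator $P\otimes A$. Its endomorphism algebra $\Gamma=(P\otimes A)(P)$ is finite over $R$, and $\Gamma/t\Gamma$ is a product according to $B'\times B''$. Lift the corresponding idempotent to $e\in\Gamma$. By Nakayama's lemma, $e\Gamma(1-e)=(1-e)\Gamma e=0$. Hence every right $A$-module is a direct sum $X'\oplus X''$, where $X'/tX'$ is a $B'$-module and $X''/tX''$ is a $B''$-module. There are no nonzero morphisms between modules of the two kinds.

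In particular, $A=A'\oplus A''$ as a right module. The module $A\otimes A'$ is of the first kind, so $A\cdot A'\subset A'$. Likewise $A\cdot A''\subset A''$. Thus $A=A'\times A''$.
\end{proof}

\subsection{Filtrations}

\begin{definition}
A \emph{filtration} of an object $X$ is a decreasing sequence of subobjects $(X^p)_{p\in\Z}$ with $X^p=X$ for $p\ll0$ and $X^p=0$ for $p\gg0$. We put $\gr^pX:=X^p/X^{p+1}$. The \emph{degree} of the filtration is
\begin{equation}\label{eq:degree}
\deg(X^\bullet):=\sum_pp\,\FP(\gr^pX)=\sum_{p\geq1}\FP(X^p)-\sum_{p\leq0}\FP(X/X^p).
\end{equation}
An \emph{algebra filtration} of an algebra $A$ is a filtration with $\one\subset A^0$ and $A^p\cdot A^q\subset A^{p+q}$.
\end{definition}

A one-parameter subgroup $\lambda$ of $G_\alpha$ is a $\Z$-grading of each $\K^{\alpha_i}$. For $A\in\Alg_\alpha$, let $A^p$ be the sum of the weight spaces of weight at least $p$.

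\begin{lemma}\label{lem:oneps}
The limit $\lim_{t\to0}\lambda(t)A$ exists if and only if $A^\bullet$ is an algebra filtration. In this case the limit is isomorphic to $\gr A$. Every algebra filtration arises from some $\lambda$.
\end{lemma}

\begin{proof}
Under $\lambda(t)$, a component of the $\End(P)$-action from weight $p$ to weight $r$ is multiplied by $t^{r-p}$. The component of the unit in weight $r$ is multiplied by $t^r$. A component of $\mu$ from weights $(p,q)$ to weight $r$ is multiplied by $t^{r-p-q}$. The limit exists exactly when no negative exponent occurs, and it retains the components with exponent zero. For the last claim, split the filtration of each vector space $A(P_i)$.
\end{proof}

The next lemma is classical for algebras over a field.

\begin{lemma}\label{lem:cone}
The variety $\Alg_\alpha$ has at most one closed orbit.
\end{lemma}

\begin{proof}
Given $A$, choose a composition series $\one=B_0\subset B_1\subset\dots\subset B_r=A$. Consider the filtration with $\gr^0A=B_0$ and $\gr^{-r-j}A=B_j/B_{j-1}$ for $1\leq j\leq r$. It is an algebra filtration, because $A^p=A$ for $p\leq-2r$. The algebra $\gr A$ is the direct sum of $\one$ and a semisimple object with zero multiplication, so it depends only on $\alpha$. By Lemma \ref{lem:oneps}, it lies in the closure of every orbit.
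\end{proof}

\section{Exactness and semistability}\label{sec:git}

\subsection{A numerical criterion for exactness}

Let $\cM$ be an exact module category, and let $m^\bullet$ be a filtration of a nonzero object $m\in\cM$. The algebra $E=\iEnd(m)$ has the algebra filtration
\[
E^p:=\bigcap_q\ker\big(E\to\iHom(m^q,m/m^{p+q})\big).
\]
Thus $E^p$ is the largest subobject of $E$ whose action maps each $m^q$ into $m^{p+q}$.

\begin{lemma}\label{lem:end}
We have $\gr E\cong\iEnd(\gr m)$ as algebras, and $\deg(E^\bullet)=0$.
\end{lemma}

\begin{proof}
The action of $\gr E$ on $\gr m$ gives monomorphisms
\[
\gr^pE\to\bigoplus_q\iHom(\gr^qm,\gr^{p+q}m).
\]
Their sum is a morphism of algebras $\gr E\to\iEnd(\gr m)$. By Lemma \ref{lem:form}(i), both sides have Frobenius--Perron dimension $b(m,m)$, so it is an isomorphism. Hence
\[
\deg(E^\bullet)=\sum_{q,r}(r-q)\,b(\gr^qm,\gr^rm),
\]
which is zero because $b$ is symmetric.
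\end{proof}

\begin{theorem}\label{thm:numerical}
An algebra $A$ in $\cC$ is exact if and only if $\deg(A^\bullet)\leq0$ for every algebra filtration $A^\bullet$.
\end{theorem}

\begin{proof}
If $A$ is not exact, it has a nonzero nilpotent ideal $N$ by Theorem \ref{thm:csz}. Let $A^p$ be the $p$-th power of $N$ for $p\geq1$, and let $A^p=A$ for $p\leq0$. This is an algebra filtration of positive degree.

Now let $A$ be exact, and let $A^\bullet$ be an algebra filtration. Filter the regular module $m=A\in\cC_A$ by the right ideals $m^q:=A^q\cdot A$. Let $E^\bullet$ be the resulting filtration of $\iEnd(m)=A$. Since $A^p\cdot m^q\subset m^{p+q}$, we have $A^p\subset E^p$ for all $p$. By \eqref{eq:degree} and Lemma \ref{lem:end}, we get $\deg(A^\bullet)\leq\deg(E^\bullet)=0$.
\end{proof}

\subsection{Quotients of simple algebras}

We recall the facts that we need from \cite[Section 2]{King} and \cite[Chapter 3]{New}. Let $V$ be a closed invariant subvariety of a faithful representation of a reductive group $G$, and let $\chi$ be a character of $G$.
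\begin{itemize}
\item A point $x\in V$ is \emph{$\chi$-semistable} if and only if $\langle\chi,\lambda\rangle\geq0$ for every one-parameter subgroup $\lambda$ such that $\lim_{t\to0}\lambda(t)x$ exists. It is \emph{$\chi$-stable} if and only if the inequality is strict for all nontrivial such $\lambda$.
\item The semistable points form an open subset, which has a good quotient $\pi$. In particular, $\pi$ is an affine surjective categorical quotient, and it sends closed invariant subsets to closed subsets.
\item The quotient is projective over $\operatorname{Spec}\K[V]^G$, whose points are the closed orbits in $V$. If all semistable points are stable, then the fibers of $\pi$ are the orbits.
\end{itemize}

\begin{theorem}\label{thm:git}
For each $\alpha$, there are positive integers $\theta_i$ such that the exact algebras are precisely the semistable points of $\Alg_\alpha$ for the character $\chi=\prod_i\det_i^{-\theta_i}$. The simple algebras form an open subset $Y_\alpha$ of $\Ind_\alpha$, and there is a good quotient $\pi\colon Y_\alpha\to X_\alpha$ with $X_\alpha$ projective.
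\end{theorem}

\begin{proof}
For $\theta\in\mathbb{R}^I$, regard $\chi_\theta:=\prod_i\det_i^{-\theta_i}$ as a real character, and define semistability by the numerical condition above. If $\lambda$ induces the algebra filtration $A^\bullet$, then
\begin{equation}\label{eq:pairing}
\langle\chi_\theta,\lambda\rangle=-\sum_{p,i}p\,\theta_i\,[\gr^pA:S_i].
\end{equation}
By Lemma \ref{lem:oneps} and Theorem \ref{thm:numerical}, the semistable points for $\theta^0:=(\FP S_i)_i$ are the exact algebras.

The vector $\theta^0$ may be irrational, so we replace it. Let $T\subset G_\alpha$ be the diagonal torus. Every one-parameter subgroup is conjugate into $T$. Hence, by Farkas' lemma, $A$ is $\chi_\theta$-semistable if and only if, for every $g\in G_\alpha$, the character $\chi_\theta|_T$ lies in the cone spanned by the $T$-weights occurring in $gA$. Only finitely many cones arise, and they are rational. So the semistable locus depends only on the signs ($+$, $0$ or $-$) of finitely many rational linear forms in $\theta$. Add the coordinates $\theta_i$ to these forms. The set of all $\theta$ with the same signs as $\theta^0$ is a nonempty open cone in a rational subspace, so it contains an integral point. This proves the first claim.

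By Theorem \ref{thm:csz}, the semistable locus of the closed subvariety $\Ind_\alpha$ is $Y_\alpha$. Its quotient is projective by Lemma \ref{lem:cone}.
\end{proof}

\begin{corollary}\label{cor:limit}
Let $S$ be a smooth irreducible curve, $s\in S$, and $A$ a family of simple algebras over $S\setminus\{s\}$. Then there are a smooth irreducible curve $S'$, a nonconstant morphism $S'\to S$ whose image contains $s$, and a family of simple algebras over $S'$ which is generically isomorphic to the pullback of $A$.
\end{corollary}

\begin{proof}
After shrinking $S$, the family is given by a morphism $a\colon S\setminus\{s\}\to Y_\alpha$. Let $Z$ be the closure of $Z_0:=\{(g\,a(t),t)\mid g\in G_\alpha,\ t\neq s\}$ in $Y_\alpha\times S$. Its image in $X_\alpha\times S$ is closed, and $X_\alpha$ is projective, so $Z$ has a point over $s$. Choose an irreducible curve in $Z$ through this point with generic point in the constructible set $Z_0$. Take for $S'$ a smooth finite cover of this curve whose generic point lifts to $G_\alpha\times S$.
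\end{proof}

\subsection{Commutative algebras}

For commutative algebras, no two isomorphism classes are identified in the quotient.

\begin{theorem}\label{thm:comm}
Suppose that $\cC$ is braided. For each $\alpha$, the simple commutative algebras in $\Alg_\alpha$ have a projective good quotient $\mathrm{Com}_\alpha(\cC)$, whose points are their isomorphism classes.
\end{theorem}

\begin{proof}
The commutative algebras form a closed invariant subvariety of $\Ind_\alpha$. As in Theorem \ref{thm:git}, its semistable points are the simple ones, and they have a projective quotient. It remains to show that such an algebra $A$ is stable.

Let $A^\bullet$ be the algebra filtration induced by a nontrivial $\lambda$. By commutativity, $A\cdot A^1$ is an ideal, and its $p$-th power lies in $A\cdot A^p$. So this ideal is nilpotent, and $A^1=0$. Thus all weights of $\lambda$ are at most zero, and one of them is negative. Since all $\theta_i$ are positive, \eqref{eq:pairing} gives $\langle\chi,\lambda\rangle>0$.
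\end{proof}

\section{The variety of module categories of $\cC$}\label{sec:moduli}

\subsection{Construction}

A \emph{Lagrangian algebra} in the Drinfeld center $\cZ(\cC)$ is a simple commutative algebra of Frobenius--Perron dimension $\FP(\cC)$. Let $\cM$ be an indecomposable exact module category. The action of $\cZ(\cC)$ on $\cM$ gives a tensor functor to the category of $\cC$-module endofunctors of $\cM$. The value of its right adjoint at $\id_{\cM}$ is an algebra $L(\cM)$, called the full center or adjoint algebra \cite{Dav10,Shi}.

\begin{theorem}[{\cite[Theorem 4.5]{SY26}}]\label{thm:sy}
The map $\cM\mapsto L(\cM)$ is a bijection from the equivalence classes of indecomposable exact $\cC$-module categories to the isomorphism classes of Lagrangian algebras in $\cZ(\cC)$.
\end{theorem}

For fusion categories in characteristic zero, this is \cite[Proposition 4.8]{DMNO}.

\begin{definition}
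We put $\Mod(\cC):=\coprod_\beta\mathrm{Com}_\beta(\cZ(\cC))$, where $\beta$ runs over the dimension vectors of $\cZ(\cC)$ with $\FP(\beta)=\FP(\cC)$.
\end{definition}

There are finitely many such $\beta$. Note that $\Mod(\cC)$ depends only on $\cZ(\cC)$, so it is a Morita invariant of $\cC$.

\begin{theorem}\label{thm:moduli}
The variety $\Mod(\cC)$ is projective, and its points are the equivalence classes of indecomposable exact $\cC$-module categories. Moreover:
\begin{enumerate}
\item If $A$ is a family of simple algebras over a variety $S$, then $s\mapsto\cC_{A_s}$ is a morphism $S\to\Mod(\cC)$.
\item The induced morphisms $X_\alpha\to\Mod(\cC)$ are finite, and those with $\FP(\alpha)\leq\FP(\cC)$ are jointly surjective.
\item A subset of $\Mod(\cC)$ is closed if and only if its preimage under every morphism in (i) is closed.
\end{enumerate}
\end{theorem}

\begin{proof}
The first sentence follows from Theorems \ref{thm:comm} and \ref{thm:sy}.

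(i) Put $L_s:=L(\cC_{A_s})$, and let $Q\in\cZ(\cC)$ be projective, with half-braiding $\gamma$. Morphisms of module functors from $Q\otimes-$ to the identity of $\cC_{A_s}$ are bimodule morphisms $Q\otimes A_s\to A_s$. So the definition of $L_s$ gives
\begin{equation}\label{eq:center}
L_s(Q)=\{\varphi\in\Hom_{\cC}(Q,A_s)\mid\mu(\varphi\otimes\id)=\mu(\id\otimes\varphi)\gamma_{A_s}\}.
\end{equation}
The product of $\varphi\in L_s(Q)$ and $\varphi'\in L_s(Q')$ is $\mu(\varphi\otimes\varphi')\in L_s(Q\otimes Q')$, and the unit is induced by that of $A_s$.

The forgetful functor $\cZ(\cC)\to\cC$ is surjective, so $Q$ is projective in $\cC$ \cite[Theorem 2.5]{EO04}. Hence \eqref{eq:center} is the fiberwise kernel of a morphism of vector bundles on $S$, and its dimension is upper semicontinuous. Let $Q_j$ be the projective covers of the simple objects $Z_j$ of $\cZ(\cC)$. The sum
\[
\sum_j\FP(Z_j)\dim L_s(Q_j)=\FP(L_s)=\FP(\cC)
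\]
does not depend on $s$. As its coefficients are positive, each $\dim L_s(Q_j)$ is locally constant. Since $S$ is reduced, the spaces \eqref{eq:center} form subbundles. By the formulas above, they form a family of Lagrangian algebras. Local trivializations give morphisms to $\Mod(\cC)$, which agree on overlaps.

(ii) By (i), we have a $G_\alpha$-invariant morphism $Y_\alpha\to\Mod(\cC)$, and it factors through $X_\alpha$. Since $X_\alpha$ is projective, it suffices to show that the fibers are finite. An algebra in $Y_\alpha$ lying over $\cM$ has the form $\iEnd(m)$ with $m\in\cM$. Choose a composition series of $m$. By Lemmas \ref{lem:oneps} and \ref{lem:end}, the simple algebra $\iEnd(\gr m)$ lies in the orbit closure of $\iEnd(m)$, so both have the same image in $X_\alpha$. By Lemma \ref{lem:form}(ii), only finitely many semisimple objects $m'$ satisfy $b(m',m')=\FP(\alpha)$. This proves finiteness. Surjectivity follows from Lemma \ref{lem:form}(iii).

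(iii) Let $Z\subset\Mod(\cC)$ have closed preimage in every $Y_\alpha$. These preimages are invariant, so their images in the $X_\alpha$ are closed. By (ii), $Z$ is a finite union of closed sets.
\end{proof}

Since $\Mod(\cC)$ is separated, the fibers over $s$ in Corollary \ref{cor:limit} are unique up to Morita equivalence.

\begin{example}\label{ex:taft}
Suppose that $\K$ has characteristic zero, and let $\zeta$ be a primitive $n$-th root of unity, $n\geq2$. The Taft algebra is generated by a grouplike element $\mathsf g$ and a skew-primitive element $\mathsf z$, with the conventions of \cite{Pae26}. For $d\mid n$ and $t\in\K$, define an algebra in $\cT$ by
\begin{gather*}
A_t=\K\langle u,w\rangle/(u^{n/d}=1,\ w^n=1,\ uw=\zeta^{-d}wu),\\
\mathsf g\cdot u=\zeta^{-d}u,\qquad\mathsf g\cdot w=\zeta^{-1}w,\qquad\mathsf z\cdot u=0,\qquad\mathsf z\cdot w=t.
\end{gather*}
For $t\neq0$, the generators $u$ and $w/t$ identify $A_t$ with the algebra defining $\cM_{d,\lambda}$, where $\lambda=t^{-n}$.

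For $t=0$, the element $\mathsf z$ acts by zero. The invariant element $uw^{-d}$ generates a copy of $\K^{n/d}$, whose primitive idempotents are permuted cyclically under conjugation by $w$. If $e$ is one of them, then $A_0$ is Morita equivalent to $eA_0e\cong\K[w^{n/d}]$. This is the group algebra of the subgroup of order $d$ of the invertible objects of $\cT$. Its module category is therefore the limit of $\cM_{d,\lambda}$ as $\lambda\to\infty$. For $d=1$, the limit is $\cT$ itself, whose projective objects form the upper cell $2$-representation.

These limits are the non-semisimple module categories in the classification of \cite[Section 4.3]{EO04}. Hence there is a bijective morphism $\coprod_{d\mid n}\mathbb{P}^1\to\Mod(\cT)$.
\end{example}

\subsection{Semisimple and invertible module categories}

For braided $\cC$, let $\Pic(\cC)\subset\Mod(\cC)$ be the set of invertible module categories. An algebra $A$ is \emph{Azumaya} if the two morphisms from $A\otimes A$ to the internal endomorphisms of the object $A$, given by two-sided multiplication, are invertible. In this case $X\mapsto A\otimes X$ is an equivalence from $\cC$ to $A$-bimodules \cite[Theorem 3.1]{VZ}, so $A$ is simple. For a simple algebra $A$, the category $\cC_A$ is invertible if and only if $A$ is Azumaya \cite[Section 3]{DN13}.

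\begin{theorem}\label{thm:affine}
The semisimple module categories form an affine open subset of $\Mod(\cC)$. If $\cC$ is braided, then $\Pic(\cC)$ is also an affine open subset.
\end{theorem}

\begin{proof}
Let $O$ be one of the two subsets, and let $W_\alpha$ be its preimage in $Y_\alpha$. It suffices to show that $W_\alpha$ is open and affine. Indeed, $W_\alpha$ is a union of fibers of $\pi$, so $\pi(W_\alpha)=\operatorname{Spec}\K[W_\alpha]^{G_\alpha}$ is then open and affine. By Theorem \ref{thm:moduli}, the set $O$ is open and is the target of a finite surjective morphism from an affine variety. So it is affine by Chevalley's theorem.

First consider the semisimple case. By Theorem \ref{thm:git} for vector spaces, the semisimple $\K$-algebras of a given dimension form the semistable locus of the variety of all such algebras. This locus has finitely many orbits, so its quotient is finite, and the locus is affine. Now $A\mapsto\End_A(P\otimes A)=(P\otimes A)(P)$ is a morphism from the affine variety $\Ind_\alpha$ to a variety of $\K$-algebras. The preimage of the semisimple locus is open and affine. It equals $W_\alpha$, because semisimple module categories are exact.

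Now let $\cC$ be braided. The spaces $\Hom(P_i\otimes A,A)$ and $\Hom(A\otimes P_i,A)$ are fiberwise kernels of morphisms of vector bundles on $\Ind_\alpha$. Their dimensions depend only on $\alpha$, so they form vector bundles. The Azumaya condition says that certain morphisms from the bundles $\Hom(P_i,A\otimes A)$ to these bundles are invertible. Hence $W_\alpha$ is empty or the nonvanishing locus of a section of a line bundle on $\Ind_\alpha$. In both cases it is open and affine.
\end{proof}

A variety which is both affine and projective is finite. This gives the next two results.

\begin{corollary}
Every closed subvariety of $\Mod(\cC)$ of positive dimension contains a non-semisimple module category.
\end{corollary}

\begin{corollary}\label{cor:aniso}
Suppose that $\cC$ is braided and that $\one$ is its only simple commutative algebra. Then $\Mod(\cC)=\Pic(\cC)$, and this group is finite.
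\end{corollary}

\begin{proof}
Let $\cM\in\Mod(\cC)$. The braiding gives a central tensor functor $a\colon\cC\to\cC^*_{\cM}$. Its image $\cE$ is an indecomposable exact $\cC$-module category. So the internal End of $\one\in\cE$ is a simple algebra. It is commutative, of dimension $\FP(\cC)/\FP(\cE)$ \cite[Proposition 8.8.8, Lemma 6.2.4]{EGNO}. The hypothesis gives $\FP(\cE)=\FP(\cC)=\FP(\cC^*_{\cM})$. Hence $a$ is an equivalence \cite[Section 6.3]{EGNO}. The same holds for the reversed braiding, so $\cM$ is invertible \cite{DN13}. Thus $\Mod(\cC)$ is affine by Theorem \ref{thm:affine}.
\end{proof}

Corollary \ref{cor:aniso} applies to the completely anisotropic non-semisimple modular category of Ostrik and Utiralova \cite[Theorem 1.4]{OU26}.

\subsection{Local dimension}

\begin{proposition}\label{prop:dim}
The dimension of $\Mod(\cC)$ at $\cM$ is at most $\dim\Ext^2_{\cC^*_{\cM}}(\one,\one)$.
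\end{proposition}

\begin{proof}
Let $Z$ be an irreducible component containing $\cM$. By Theorem \ref{thm:moduli}(ii) and the closedness property of $\pi$, some irreducible closed subset of some $Y_\alpha$ maps onto $Z$. Replace each algebra $B$ of this family by the Morita equivalent algebra $P\otimes B\otimes P^*$, and take the closure of the union of the resulting orbits. We obtain an irreducible closed invariant subset $Y'$ of some $Y_\beta$ which maps onto $Z$. It contains an algebra $A$ over $\cM$ which is projective as an object of $\cC$.

The morphism $Y'\to Z$ is constant on orbits, and a generic orbit in $Y'$ has dimension at least $\dim G_\beta A$. Hence
\[
\dim Z\leq\dim Y'-\dim G_\beta A\leq\dim\operatorname{coker}\big(\operatorname{Lie}G_\beta\to T_A\Alg_\beta\big).
\]
The cokernel is the space of first-order deformations of $A$ up to isomorphism. The projective object $A$ has no nontrivial deformations, and the unit is determined by the multiplication. So the cokernel embeds into the second cohomology of the Hochschild complex $\Hom_{\cC}(A^{\otimes\bullet},A)$.

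The object $A$ is also injective. In the category of $A$-bimodules we thus have
\[
\Ext^j(A\otimes X\otimes A,A)\cong\Ext^j_{\cC}(X,A)=0,\qquad j>0,\ X\in\cC.
\]
Therefore the bar resolution computes $\Ext^\bullet(A,A)$ in bimodules, and the second Hochschild cohomology is $\Ext^2_{\cC^*_{\cM}}(\one,\one)$.
\end{proof}

\begin{remark}
The deformations in \cite{GHS23,FGSW26} keep the underlying category of $\cM$ fixed. The families in $\Mod(\cC)$ need not do so, as the points at infinity in Example \ref{ex:taft} show.
\end{remark}

\section{$2$-representation theory with a fixed apex}\label{sec:fiat}

Let $\cS$ be a monoidal category whose delooping is a fiat $2$-category \cite{MM11}. A $2$-representation $\cN$ is \emph{simple} if it is nonzero and has no nonzero proper $\cS$-stable ideal. It is then transitive. Its \emph{apex} is the unique maximal two-sided cell which does not act by zero \cite{CM19}.

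We reduce to finite tensor categories by the methods of \cite{MMMT19,MMMTZ21}; see \cite{DS26} for related results. We include a proof of the form of this reduction that we need.

Write $\overline{\cS}$ and $\overline{\cN}$ for the projective abelianizations. Their projective objects form $\cS$ and $\cN$. The tensor product and the action extend to right exact bifunctors, and the objects of $\cS$ act by exact functors. We use the following two results.

\begin{theorem}\label{thm:known}
Let $\cN$ be a simple $2$-representation with apex $\cJ$.
\begin{enumerate}
\item \cite[Section 4]{MMMT19} For $0\neq X\in\cN$, we have $\overline{\cN}\simeq\overline{\cS}_A$, where $A=\iEnd(X)\in\overline{\cS}$.
\item \cite[Theorem 2]{KMMZ} For $G\in\cJ$ and $X\in\overline{\cN}$, the object $G\otimes X$ is projective.
\end{enumerate}
\end{theorem}

Fix a cell $\cJ$ which is the apex of some simple $2$-representation, and put $F:=\bigoplus_{G\in\cJ}G$. Two-sided cells are stable under duality, so $F^*\cong F$.

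\begin{lemma}\label{lem:ann}
Let $\cN$ be a simple $2$-representation with apex $\cJ$.
\begin{enumerate}
\item The functor $F\otimes-$ is faithful on $\overline{\cN}$.
\item Every two-sided tensor ideal $\cI$ of $\cS$ with $\id_F\notin\cI$ annihilates $\cN$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cells above $\cJ$ act by zero, so $\add(F\otimes\cN)$ is $\cS$-stable. By transitivity, it equals $\cN$. For $0\neq X\in\overline{\cN}$, there is thus $Y\in\cN$ with $0\neq\Hom(F\otimes Y,X)\cong\Hom(Y,F\otimes X)$. Since $F\otimes-$ is exact, it is faithful.

(ii) The morphisms of $\cI$ between objects of $\add F$ lie in the radical of $\add F$. The $r$-th power of this radical is zero for some $r$. Let $\beta_j\colon G_j\to\one$, $1\leq j\leq r$, be morphisms in $\cI$. Up to summands which act by zero, $\id_F\otimes\beta_1\otimes\dots\otimes\beta_r$ is a composite of $r$ radical morphisms in $\add F$. By (i), the morphism $\beta_1\otimes\dots\otimes\beta_r$ acts by zero on $\cN$.

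The action of $\cI$ generates an $\cS$-stable ideal of $\cN$. By rigidity, this ideal is generated by the morphisms $\beta\otimes\id_X$, where $\beta\in\cI$ has target $\one$. By naturality, each of its elements with target $Y$ factors through some $\beta\otimes\id_Y$. Inductively, a composite of $r$ elements factors through some $\beta_1\otimes\dots\otimes\beta_r\otimes\id_Y$. So the ideal is nilpotent. As $\cN$ is simple, it is zero.
\end{proof}

\begin{proposition}\label{prop:reduction}
There is a finite tensor category $\cD_{\cJ}$ such that the equivalence classes of simple $2$-representations with apex $\cJ$ correspond bijectively to the Morita classes of simple algebras in $\cD_{\cJ}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:ann}(ii), all these $2$-representations have the same annihilator. We replace $\cS$ by the quotient. They are then faithful, and every nonzero tensor ideal contains $\id_F$. In particular, $\cJ$ is the greatest cell. Fix one such $2$-representation $\cM$, and write $\overline{\cM}=\overline{\cS}_A$ with $A=\iEnd(X)$. Let $\cD_{\cJ}$ be the category of $A$-bimodules in $\overline{\cS}$. Let $\cN$ be another such $2$-representation.

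\medskip
First, we construct a nonzero right exact module functor $\overline{\cM}\to\overline{\cN}$. The category $\add F$ is a $2$-representation of the fiat category $\cS\boxtimes\cS^{\mathrm{rev}}$. It is simple, because a stable ideal of it is the restriction of the tensor ideal that it generates. Its apex is $\cJ\times\cJ$. The object $F\otimes A$ has a presentation by objects of $\add F$. So Theorem \ref{thm:known}(ii) shows that $H:=F\otimes F\otimes A\otimes F$ lies in $\add F$.

We have $A\otimes X\neq0$ and $X\in\add(F\otimes\cM)$. By Lemma \ref{lem:ann}(i), the object $H$ acts nontrivially on $\cM$. Hence $H\neq0$, and it acts nontrivially on $\cN$. So $A\otimes Y\neq0$ for some $Y\in\cN$, and $-\otimes Y\colon\overline{\cS}_A\to\overline{\cN}$ is the desired functor.

\medskip
Second, the functor $F\otimes-$ is exact and faithful on $\overline{\cM}\oplus\overline{\cN}$, and it splits all short exact sequences by Theorem \ref{thm:known}(ii). Hence every module endofunctor of this category is exact. Its adjoints are again module functors, since $\cS$ is rigid. So the module endofunctors form a finite multitensor category. The identity functors of $\overline{\cM}$ and $\overline{\cN}$ are indecomposable by transitivity, hence simple \cite[Theorem 4.3.8]{EGNO}.

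It follows that $\cD_{\cJ}$, which is the category of module endofunctors of $\overline{\cM}$ with the reversed product, is a finite tensor category. Moreover, the module functors $\overline{\cN}\to\overline{\cM}$ form an indecomposable exact module category over these endofunctors. By the first step and adjunction, it contains some $\Phi\neq0$.

\medskip
Third, an algebra $B$ in $\cD_{\cJ}$ is an algebra in $\overline{\cS}$ together with a morphism of algebras $A\to B$. Its ideals are the same in both categories. Let $\cN_B=\add(\cS\otimes B)$ be the category of projective objects of $\overline{\cS}_B$. By rigidity, a stable ideal of $\cN_B$ is determined by its intersections with the spaces $\Hom_B(G\otimes B,B)=\Hom(G,B)$, $G\in\cS$. These intersections define an ideal of $B$. So $\cN_B$ is simple if $B$ is. Its apex is $\cJ$, because restriction $\overline{\cS}_B\to\overline{\cS}_A$ is a faithful module functor.

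Bimodules between two such algebras, and their relative tensor products, are the same in $\overline{\cS}$ and in $\cD_{\cJ}$. Hence $\cN_B\simeq\cN_{B'}$ if and only if $B$ and $B'$ are Morita equivalent in $\cD_{\cJ}$.

\medskip
It remains to see that $\cN$ is of this form. If $\Phi$ killed a nonzero object $Y$, it would kill the nonzero projective object $F\otimes Y$. By transitivity, it would then be zero. So $\Phi$ is exact and faithful. By the Barr--Beck theorem, $\overline{\cN}$ is the category of modules over the monad $\Phi\Phi^L$, where $\Phi^L$ is the left adjoint. This monad is an algebra $B$ in $\cD_{\cJ}$, so $\cN\simeq\cN_B$. Finally, $B$ is the internal End of $\Phi$ in an indecomposable exact module category, so it is simple.
\end{proof}

There are finitely many cells. Together with Theorem \ref{thm:moduli}, this gives the following.

\begin{theorem}\label{thm:fiat}
The equivalence classes of simple $2$-representations of $\cS$ are the points of the projective variety $\coprod_{\cJ}\Mod(\cD_{\cJ})$, where $\cJ$ runs over their apexes. In particular, either there are finitely many of them, or they contain a projective curve.
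\end{theorem}

\section{A fiat tensor category with finitely many simple $2$-representations}\label{sec:counter}

In this section $\K=\mathbb{C}$, and $\cC$ denotes one particular category. The families $\cM_{d,\lambda}$ come from deforming a relation $z^n=0$ to $z^n=\lambda$. We construct a braided Hopf algebra whose only relation has nontrivial self-braiding, which rules out such a deformation. Nichols algebras of this kind appear in the work of Creutzig and Lentner \cite{CL26}.

\subsection{The category}

Let $\xi$ be a primitive $16$-th root of unity. There is a braided Ising category with simple objects $\one,\psi,\sigma$ and with $\sigma\otimes\sigma=\one\oplus\psi$, whose braiding satisfies
\[
c_{\psi,\psi}=-1,\qquad c_{\sigma,\sigma}=\xi\,\id_{\one}\oplus\xi^{-3}\,\id_\psi,
\]
see \cite[Appendix B]{DGNO}. Let $\cB$ be its Deligne product with the category of $\Z/16\Z$-graded vector spaces, whose generator $g$ is given the self-braiding $-\xi^3$. Put
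\[
V:=\sigma\boxtimes g,\qquad U:=\one\boxtimes g^2,\qquad W:=\psi\boxtimes g^2.
\]
Then $V\otimes V=U\oplus W$, and
\begin{equation}\label{eq:braid}
c_{V,V}|_W=-1,\qquad c_{V,V}|_U=-\xi^4\neq-1,\qquad c_{W,W}=\xi^4\neq1.
\end{equation}

The tensor algebra of $V$ is a Hopf algebra in $\cB$ with $V$ primitive. By \eqref{eq:braid}, the subobject $W$ is also primitive, so it generates a Hopf ideal. Let $\Lambda$ be the quotient. The object $V^{\otimes3}$ has length two. Its simple subobjects $W\otimes V$ and $V\otimes W$ are distinct, because the associativity matrix of $\sigma^{\otimes3}$ has no zero entry. Hence
\[
\Lambda=\one\oplus V\oplus U.
\]
The component $U\to V\otimes V$ of the coproduct is the restriction of $1+c_{V,V}$, so it is injective.

\begin{definition}
Let $\cC$ be the finite tensor category of right $\Lambda$-comodules in $\cB$, and let $F\colon\cC\to\cB$ be the forgetful functor.
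\end{definition}

\begin{lemma}\label{lem:fiat}
The category $\cC$ and the category of $\Lambda$-modules in $\cB$ are non-semisimple and of finite representation type. Moreover, $\cC$ has a pivotal structure for which every non-projective indecomposable object has nonzero dimension.
\end{lemma}

\begin{proof}
Both categories consist of the modules over a graded algebra $H=\one\oplus H_1\oplus H_2$ in $\cB$, namely the dual of $\Lambda$ or $\Lambda$ itself. Here $H_1=\sigma\boxtimes g^{\pm1}$, and $H_2=H_1\cdot H_1$ is invertible. Both are finite tensor categories, so each is the module category of a self-injective $\mathbb{C}$-algebra $\Gamma$.

The simple modules are the simple objects $S$ of $\cB$. The projective cover of $S$ has radical layers $S$, $H_1\otimes S$ and $H_2\otimes S$. So $\Gamma$ is not semisimple, and $\rad^2\Gamma$ is its socle. The socle annihilates every non-projective indecomposable module. The separated quiver of $\Gamma/\rad^2\Gamma$ is a disjoint union of diagrams of type $\mathsf{A}_3$. By \cite[Section X.2]{ARS}, the representation type is finite, and the underlying object of a non-projective indecomposable module has the form
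\begin{equation}\label{eq:shape}
(x\boxtimes g^a)\oplus(y\boxtimes g^{a+1}).
\end{equation}

Give $\cB$ the spherical structure with positive dimensions. The twist of $V$ is the partial trace of $c_{V,V}$, namely $-(1+\xi^4)/\sqrt2=\pm\xi^2$. Since $H_1$ is primitive, it acts on a dual module by minus the braided transpose of its action. On a double dual the signs cancel, and the $H_1$-strand acquires a curl. So the double dual of $X\in\cC$ is $X$ with the action of $H_1$ multiplied by a fixed $16$-th root of unity. Rescaling the pivotal structure of $\cB$ by a suitable character of $\Z/16\Z$ cancels this factor. We obtain a pivotal structure on $\cC$.

Its dimensions are computed on underlying objects by $\dim(x\boxtimes g^a)=\FP(x)z^a$, for some root of unity $z$. The comodule $\Lambda$ is projective, so $0=\dim\Lambda=1+\sqrt2z+z^2$. Hence $z$ is not real, and every nonzero object of the form \eqref{eq:shape} has nonzero dimension.
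\end{proof}

\subsection{Exact module categories}

The next proof follows the method used for the Taft algebra in \cite[Section 4.3]{EO04}.

\begin{proposition}\label{prop:finite}
The set $\Mod(\cC)$ is finite.
\end{proposition}

\begin{proof}
Let $m$ be a simple object of an indecomposable exact module category, and put $A:=\iEnd(m)$. The only right ideals of $A$ in $\cC$ are $0$ and $A$. The coaction $\delta\colon A\to A\otimes\Lambda$ is a morphism of algebras in $\cB$. Let $\delta_1\colon A\to A\otimes V$ and $\delta_2\colon A\to A\otimes U$ be its components, and put $A_0:=\ker\delta_1$ and $A_1:=\ker\delta_2$.

By coassociativity, $(\delta_1\otimes\id)\delta_1$ is $\delta_2$ followed by a monomorphism, while $(\delta_1\otimes\id)\delta_2$ and $(\delta_2\otimes\id)\delta_1$ vanish. So $A_0\subset A_1$, the subobject $A_0$ is the subalgebra of coinvariants, and we have embeddings of $A_0$-bimodules
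\begin{equation}\label{eq:layers}
A_1/A_0\hookrightarrow A_0\otimes V,\qquad A/A_1\hookrightarrow A_0\otimes U.
\end{equation}
Moreover, $\delta_1(A)\subset A_1\otimes V$. Hence $A_1=A_0$ implies $\delta_2=0$, and so $A=A_0$.

If $N$ and $N'$ are nonzero ideals of $A_0$, then $N\cdot A=N'\cdot A=A$, so $N\cdot N'\neq0$. By Theorem \ref{thm:csz}, the algebra $A_0$ is simple in $\cB$. Its bimodules thus form a fusion category \cite[Theorem 2.18]{ENO}. The tensor functor $X\mapsto A_0\otimes X$ from $\cB$ to this category preserves Frobenius--Perron dimensions. As $\FP(V)=\sqrt2<2$, the bimodule $A_0\otimes V$ is simple.

Suppose that $A\neq A_0$. Then $\delta_1\colon A_1\to A_0\otimes V$ is a split epimorphism of bimodules. Restricting a section to $V$, we get a morphism $v\colon V\to A$ with
\[
\delta v=v\otimes1+1\otimes\id_V,\qquad\mu(v\otimes\id_{A_0})=\mu(\id_{A_0}\otimes v)c_{V,A_0}.
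\]
The first identity gives
\[
\delta\mu(v\otimes v)=\mu(v\otimes v)\otimes1+(v\otimes\id_V)(1+c_{V,V})+1\otimes\mu_\Lambda.
\]
The last two terms vanish on $W$. So $w:=\mu(v\otimes v)|_W$ takes values in $A_0$. The second identity gives $\mu(w\otimes\id_{A_0})=\mu(\id_{A_0}\otimes w)c_{W,A_0}$. In particular,
\[
\mu(w\otimes w)=\mu(w\otimes w)c_{W,W}=\xi^4\mu(w\otimes w),
\]
so $\mu(w\otimes w)=0$. Thus $A_0\cdot w(W)$ is an ideal of $A_0$ with zero square, and $w=0$.

It follows that $v$ extends to a morphism of comodule algebras from the braided tensor product $A_0\otimes\Lambda$ to $A$. It is injective on the socle $A_0$, hence injective. By \eqref{eq:layers}, it is an isomorphism.

We have shown that $A\cong A_0$ or $A\cong A_0\otimes\Lambda$, where $A_0$ is a simple algebra in $\cB$. By Lemma \ref{lem:form}(iii), we have $\FP(A_0)\leq\FP(\cC)$. There are finitely many such $A_0$, by Ocneanu rigidity for $\cB$ and Lemma \ref{lem:form}(ii).
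\end{proof}

\subsection{Simple $2$-representations and Davydov--Yetter cohomology}

Recall that $\mathrm{H}^\bullet(F)$ is the cohomology of the complex whose $r$-cochains are the natural endomorphisms $\eta$ of $F(X_1)\otimes\dots\otimes F(X_r)$, with differential
\[
(d\eta)_{X_0,\dots,X_r}=\id\otimes\eta_{X_1,\dots,X_r}+\sum_{i=1}^r(-1)^i\eta_{X_0,\dots,X_{i-1}\otimes X_i,\dots,X_r}+(-1)^{r+1}\eta_{X_0,\dots,X_{r-1}}\otimes\id.
\]

\begin{theorem}\label{thm:counter}
The non-semisimple fiat tensor category $\cC$ has finitely many simple $2$-representations up to equivalence, and $\mathrm{H}^i(F)\neq0$ for some $i>0$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:fiat}, the unit is a direct summand of $X\otimes X^*$ for every non-projective indecomposable object $X$. So $\cC$ has two cells, like the Taft category. The bottom cell consists of the non-projective indecomposable objects, and the upper cell of the projective ones. Let $\cN$ be a simple $2$-representation.

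Suppose that the apex is the bottom cell. By Lemma \ref{lem:ann}(ii), the negligible morphisms act by zero. By Theorem \ref{thm:known}(ii), the category $\cN$ is semisimple. So $\cN$ is an indecomposable module category over the semisimplification of $\cC$, which is a fusion category \cite[Section 2]{EO22}. Ocneanu rigidity leaves finitely many possibilities.

Suppose that the apex is the upper cell. The object $P$ acts on $\overline{\cN}$ by an exact faithful functor with projective values. Tensoring with $P$ splits every short exact sequence of $\cC$, so the action on $\overline{\cN}$ is exact in the variable from $\cC$. Thus $\overline{\cN}$ is an indecomposable exact module category. Proposition \ref{prop:finite} leaves finitely many possibilities.

Finally, since $\cB$ is semisimple, the bar complex $\Hom_{\cB}(\Lambda^{\otimes\bullet},\one)$ computes $\Ext^\bullet_\Lambda(\one,\one)$ in the category of $\Lambda$-modules. For comodules $X_1,\dots,X_r$, apply all coactions and braid the copies of $\Lambda$ to the right. This gives
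\[
\delta^{(r)}\colon X_1\otimes\dots\otimes X_r\to X_1\otimes\dots\otimes X_r\otimes\Lambda^{\otimes r}.
\]
By the definition of the tensor product of comodules and the naturality of the braiding, $\varphi\mapsto(\id\otimes\varphi)\delta^{(r)}$ is a chain map from the bar complex to the Davydov--Yetter complex. It has the left inverse $\eta\mapsto\varepsilon^{\otimes r}\eta_{\Lambda,\dots,\Lambda}$, where $\varepsilon$ is the counit. This is also a chain map, because $\mu_\Lambda$ is a morphism of comodules and $\varepsilon\mu_\Lambda=\varepsilon\otimes\varepsilon$. So $\Ext^i_\Lambda(\one,\one)$ is a direct summand of $\mathrm{H}^i(F)$.

By Lemma \ref{lem:fiat}, there are finitely many non-projective indecomposable $\Lambda$-modules, and $\one$ is one of them. The syzygy functor $\Omega$ permutes them. Hence $\Omega^i\one\cong\one$ for some $i>0$, and then $\Ext^i_\Lambda(\one,\one)\neq0$.
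\end{proof}

\end{document}
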